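\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathfrak d}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Linearized kinetic limits with polynomially many collisions]{The linearized Landau and non-cutoff Boltzmann equations from Newton's laws, with polynomially many collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Le Bihan proved that the equilibrium covariance of $N$ particles interacting through a power law truncated at radius $R$ converges to the solution of the linearized Landau or non-cutoff Boltzmann equation, provided $R=o((\log\log N)^{1/6})$. For the same potentials we prove this for $R=o((\log N)^{1/4})$. If the potential is rounded to a fine staircase, we prove it for $R\le N^c$, with the same limits. We also derive the linearized Landau equation from penetrable spheres whose height is a small power of their diameter. In the last two results the dynamics is deterministic and is followed for polynomially many mean free times.
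\end{abstract}
\maketitle

\section{Introduction}

Consider $N$ classical particles which repel each other through the potential $|x/\e_{\rm eff}|^{-s}$. At low density, the gas should be described by the Boltzmann equation without cut-off if $s>1$, and by the Landau equation if $s=1$. At equilibrium, the prediction is that the time covariance of the empirical measure solves the linearized equation.

Le Bihan \cite{LB} proved this after multiplying the potential by a cut-off $\chi(|x|/R\e_{\rm eff})$, with $R\to\infty$ and $R=o((\log\log N)^{1/6})$. A particle meets about $R^2$ others per unit time, so increasing $R$ means following the gas for more mean free times. Here is an informal version of our main result, Theorem \ref{thm:main}.

\begin{claim}
The convergence proved in \cite{LB} holds for $R=o((\log N)^{1/4})$. If the truncated potential is rounded to a staircase whose mesh is a suitable power of $1/R$, it holds for $R\le N^c$, where $c>0$ is an absolute constant.
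\end{claim}

\subsection{The range of parameters}
Write the potential as $\alpha\mathcal V(|x|/\e)$, with $\mathcal V(r)=\chi(r)r^{-s}$, $\e=R\e_{\rm eff}$ and $\alpha=R^{-s}$. This form also covers $0\le s<1$, where the limit is again the Landau equation. One would like to treat every such $\mathcal V$ with $\alpha$ a power of $\e$, down to the weak coupling scaling $\alpha=\e^{1/2}$ when $s<1$. We do not prove this. Our polynomial range has a small exponent and needs a step potential. It does go far past $\log N$ mean free times, the time after which a change of one particle is expected to affect the whole gas.

\subsection{State of the art}
The Boltzmann equation was derived for short times by Lanford \cite{La}, and for long times by Deng, Hani and Ma \cite{DHM}. The latter result was extended to fixed potentials of finite range in \cite{DJW,OAI}; the times allowed in \cite{DJW} are of order $\log|\log\e|$. For hard spheres at equilibrium, the covariance was treated in \cite{Sp,BGS2,BGSS}. Tagged particle limits without cut-off are obtained in \cite{Ay,Ca}, and in \cite{BLB} for a free background gas. The closest work is \cite{LB}. Like that paper, we take the grazing limit of the collision operators from \cite{LW}.

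\section{Definition of the system and strategy of the proof}

\subsection{The dynamics}
The phase space of a particle is $\mathbb D=(\R/\mathbb Z)^3\times\R^3$. A finite configuration $\omega=\{(x_i,v_i)\}$ has energy
\[H(\omega)=\tfrac12\sum_i|v_i|^2+U(\omega),\qquad U(\omega)=\sum_{i<j}\Phi(|x_i-x_j|/\e).\]
We consider regular potentials and step potentials:
\begin{itemize}
\item[(R)] $\Phi$ is nonincreasing and continuous on $(0,\infty)$, $C^2$ on $(0,1)$, and zero on $[1,\infty)$.
\item[(S)] $\Phi(r)=\sum_{k\le p}a_k\ind_{r<r_k}$, where $1=r_1>\dots>r_{p+1}=0$ and all $a_k$ and $r_k-r_{k+1}$ are at least $\e^{1/200}$.
\end{itemize}
In case (S), the motion is free until a pair reaches a \emph{shell} $|x_i-x_j|=\e r_k$. We call this an \emph{event}. The pair receives opposite impulses along $x_i-x_j$ which conserve $H$. It crosses the shell if the energy allows, and is reflected otherwise. In both cases the flow $\phi_t$ is uniquely defined almost everywhere and preserves Lebesgue measure.

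\subsection{The stationary measure}
Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $dm=\mu M\,dx\,dv$. The Gibbs measure $\PP$ has density proportional to $e^{-U}$ with respect to the Poisson process of intensity $m$. The mean free path $\dd$ is given by $\mu\e^2\dd=1$. Put
\[S_g(\omega)=\sum_{z\in\omega}g(z),\qquad \zeta^t(g)=\mu^{-1/2}(S_g\circ\phi_t-\E S_g),\qquad C_t(g,h)=\E[\zeta^0(g)\zeta^t(h)].\]
The definition of $\PP$ gives the insertion formula
\begin{equation}\label{gnz}
\E\sum_{z\in\omega}F(z,\omega-z)=\int\E\big[e^{U(\omega)-U(\omega+z)}F(z,\omega)\big]dm(z).
\end{equation}
The exponential is at most $1$, and equals $1$ if no particle is within $\e$ of $z$. Let $\langle\cdot,\cdot\rangle$ be the product of $L^2(M\,dz)$. For $\mu\e^3$ small, the static cluster expansion gives (see \cite{Ru} and \cite[Section 4]{LB})
\begin{equation}\label{static}
\E\zeta^0(g)^2=(1+O(\mu\e^3))\langle g,g\rangle,\qquad \|\zeta^0(g)\|_{L^4}\le C\|g\|_{L^4(M\,dz)}.
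\end{equation}

\subsection{Scattering and the linearized operator}
A binary collision starts with $x_*-x=\e\nu$, $u=v-v_*$ and $u\cdot\nu>0$. It ends with velocities $v',v_*'$, and $\vartheta$ denotes the angle between $u$ and $u'=v'-v_*'$. The relative position turns by at most $\pi$, so by conservation of angular momentum the collision lasts at most $\pi\e/|u\times\nu|$. Scattering commutes with rotations and Galilean boosts, and preserves the flux measure $|u\cdot\nu|\,d\nu\,du$. We set
\[\LL_\Phi g=\int\big(g(v')+g(v_*')-g(v)-g(v_*)\big)(u\cdot\nu)_+M(v_*)\,d\nu\,dv_*,\qquad A=-v\cdot\nabla_x+\dd^{-1}\LL_\Phi .\]

\subsection{The linearized equation with a cut-off}

\begin{theorem}\label{thm:quant}
There are absolute constants $\mathfrak a,C>0$ such that, for $\e$ small, $\e^{\mathfrak a}\le\dd\le1$ and $g,h\in C_c^\infty(\mathbb D)$,
\[\Big|C_t(g,h)-\langle g,h\rangle-\int_0^tC_{t'}(Ag,h)\,dt'\Big|\le C\e^{\mathfrak a}\|g\|_{C^2}\|h\|_{C^2}.\]
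This holds for $t/\dd\le\mathfrak a|\log\e|^{1/2}$ in case {\rm(R)}, and for $t/\dd\le\e^{-\mathfrak a}$ in case {\rm(S)}.
\end{theorem}

\subsection{Derivation of the equations without cut-off}
As in \cite{LB}, let $\mathcal V(r)=\chi(r)r^{-s}$ with $s\ge0$, where $\chi\in C([0,\infty))\cap C^2([0,1))$ is decreasing, $\chi(0)=1$, and $\chi=0$ on $[1,\infty)$. Let $\LL_s$ be the linearized Boltzmann operator of $r^{-s}$, and let
\[\mathcal Kg=\frac{2\pi}{M}\nabla_v\cdot\int\frac{P_u^\perp}{|u|}\big(\nabla g(v)-\nabla g(v_*)\big)M(v)M(v_*)\,dv_*\]
be the linearized Landau operator. Define
\[(\dd_{s,\alpha},\LL_\infty)=\begin{cases}(\alpha^{2/s},\ \LL_s)&s>1,\\ (\alpha^2|\log\alpha|,\ \mathcal K)&s=1,\\ (\alpha^2,\ c_{\mathcal V}\mathcal K)&s<1,\end{cases}\]
where $c_{\mathcal V}=\frac1{16\pi^2}\int\delta(k_1)|k|^2|\hat{\mathcal V}(k)|^2dk$ is understood to be finite. We use two known facts.
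\begin{itemize}
\item[(F1)] For $g\in C_c^\infty$, $\dd_{s,\alpha}^{-1}\LL_{\alpha\mathcal V}g\to\LL_\infty g$ in $L^2(M\,dz)$ as $\alpha\to0$. See \cite{LW} and \cite[Theorem 2]{LB}.
\item[(F2)] The closure $A_\infty$ of $-v\cdot\nabla_x+\LL_\infty$ on $C_c^\infty$ generates a contraction semigroup on $L^2(M\,dz)$. This is a standard consequence of the weighted energy estimates of \cite{Guo,GS}, which propagate smoothness and rapid decay; see also \cite{Ra}.
\end{itemize}
For $1/\beta\in\mathbb N$, the \emph{rounding} of $\Phi$ with mesh $\beta$ is
\[\Phi^\beta(r)=\big(\beta+\beta\lfloor\Phi(\beta\lceil r/\beta\rceil)/\beta\rfloor\big)\ind_{r<1}.\]
It satisfies $\Phi(r+\beta)\le\Phi^\beta(r)\le\Phi(r)+\beta$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\mathfrak b>0$ with the following property. Let $\e,\alpha\to0$ in one of these regimes:
\begin{itemize}
\item[(a)] $\Phi=\alpha\mathcal V$, $\dd=\dd_{s,\alpha}$, and $\dd\,|\log\e|^{1/2}\to\infty$;
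\item[(b)] $\Phi=(\alpha\mathcal V)^\beta$, $\dd=\dd_{s,\alpha}\ge\e^{\mathfrak b}$, and $1/\beta=\lceil\dd^{-5}\rceil$;
\item[(c)] $\Phi=\alpha\ind_{r<1}$ and $\dd=\frac12\alpha^2|\log\alpha|\ge\e^{\mathfrak b}$, with $\LL_\infty=\mathcal K$.
\end{itemize}
Then, for all $g,h\in L^2(M\,dz)$ and locally uniformly in $t\ge0$,
\[\E[\zeta^0(g)\zeta^t(h)]\longrightarrow\langle e^{tA_\infty}g,h\rangle .\]
\end{theorem}

With $\tilde s=\max(s,1)$, regime (a) contains $\alpha|\log\e|^{\tilde s/4}\to\infty$. The condition in \cite[Theorem 3]{LB} is $\alpha(\log|\log\e|)^{\tilde s/6}\to\infty$.

\begin{proof}
Take $\mathfrak b=\min(\mathfrak a/2,1/2000)$, so that Theorem \ref{thm:quant} applies on bounded time intervals. By \eqref{static} we may assume $g,h\in C_c^\infty$, and $C_t(g,h)=\langle g,\gamma_\e(t)\rangle$ with $\gamma_\e(t)$ bounded in $L^2$. By (F1) and Appendix \ref{app:op}, $Ag\to A_\infty g$. By Theorem \ref{thm:quant}, subsequences of $\gamma_\e$ therefore converge weakly, locally uniformly in time, to solutions of
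\[\langle g,\gamma(t)\rangle=\langle g,h\rangle+\int_0^t\langle A_\infty g,\gamma(t')\rangle dt'.\]
By (F2) this extends to the domain of $A_\infty$. Hence $\langle e^{(t-t')A_\infty}g,\gamma(t')\rangle$ is constant in $t'$, which identifies the limit.
\end{proof}

\noindent\textbf{Notation.} From now on we measure space and time in units of $\dd$, and keep the letter $\e$ for the rescaled range. Thus $dm=\e^{-2}M\,dx\,dv$ has total mass $\mu$, the torus has side $1/\dd$, and $A=-v\cdot\nabla_x+\LL_\Phi$. We normalize $\|g\|_{C^2},\|h\|_{C^2}\le1$, and $s$ now denotes a time. Put
\[\ell=|\log\e|,\quad\eta=\e^{1/100},\quad\sigma=\e^K,\quad\delta\simeq\e^{c_1},\quad n_*=\lfloor c_2\ell\rfloor .\]
We also use a constant $\theta\le1/4$, with $\theta/\delta\in\mathbb N$. The absolute constants $1/K,\theta,c_1,c_2,\mathfrak a$ are chosen small, in this order. In case (S), the steps have heights and widths at least $\eta$. We write $a\lesssim b$ or $a=\tilde O(b)$ for $|a|\le\ell^Cb$.

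\subsection{Strategy of the proof}
A \emph{noise step} rotates each velocity by an independent rotation, uniform in the ball of radius $\sigma$ of $SO(3)$. It preserves $\PP$ and $H$. We write $\mathcal R$ for it, and set $PF(\omega)=\E_{\mathcal R}F(\mathcal R\phi_\delta\omega)$. In case (R) we take $\sigma=0$.

Section \ref{sec:dev} derives the kinetic equation up to a recollision term $B_k$, by inserting particles in the gas. Section \ref{sec:reg} bounds $B_k$ in case (R). In case (S), Sections \ref{sec:orth} and \ref{sec:noise} show that the noise, although of size $\e^K$, destroys recollisions within $O(\ell)$ mean free times. The errors then only add up over long times. Section \ref{sec:shadow} removes the noise: most noisy trajectories stay close to exact ones, which have almost the same law.

Several ideas come from earlier work. The doubling thresholds of Lemma \ref{lem:infl} are the pruning of \cite{BGS1}, and the $L^2$ duality follows \cite{BGS2,BGSS}. Difference operators are used as for Poisson processes \cite{LP}. Section \ref{sec:shadow} is a shadowing argument \cite{Bo}. It adapts the monotone quadratic form and the neutral vectors of dispersing billiards \cite{SC,Si}; see \cite{BT} for soft scatterers. Smooth repulsive potentials can have stable orbits \cite{RRT}, and we have no substitute for Section \ref{sec:shadow} in that case.

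\section{Development of the covariance}\label{sec:dev}

For a finite configuration $Z$, let $\ind_Z(\omega)$ indicate that no particle of $\omega$ is within $\e$ of $Z$. Put $D_zF(\omega)=F(\omega+z)-F(\omega)$ and $D_Z=\prod_{z\in Z}D_z$.

A functional has \emph{depth} $T$ if it is a convex combination of functions $\E_{\mathcal R}[S_f\circ\Theta]$. Here $|f|\le1+|v|$, and $\Theta$ is a composition of noise steps and of forward or backward flows of total duration at most $T$. Such a functional has variance $O(\mu)$.

\subsection{The influence of inserted particles}
A \emph{cluster} is a connected component for the relation $|x_i-x_j|\le\e$.

\begin{lemma}\label{lem:flux}
Let $y_1,\dots,y_n$ be given Lipschitz curves, and let $\omega\sim\PP$ evolve by itself. Consider the times $s$ at which a particle enters a ball $B(y_i(s),\e)$, and the cluster $\mathcal C$ of this particle. The intensity of $(s,\mathcal C,\omega_s-\mathcal C)$ is at most $ds\,\mathsf k_s(d\mathcal C)\,\PP(d\omega)$, where
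\[\int e^{(|\mathcal C|+H(\mathcal C))/2}\,\mathsf k_s(d\mathcal C)\le C\sum_i(1+|\dot y_i|).\]
On singletons, $\mathsf k_s=\sum_i((\dot y_i-v_*)\cdot\nu)_+M(v_*)\,d\nu\,dv_*$. For larger clusters the bound gains a factor $C\e$.
\end{lemma}

\begin{proof}
By stationarity, the intensity is the incoming flux of $\PP$ through the moving spheres. Apply \eqref{gnz} to the members of $\mathcal C$. The entering particle gives the stated measure, and $p$ further members carry $e^{-U(\mathcal C)}dm^{\otimes p}/p!$. Summing over spanning trees, their total weight, including the exponential, is at most $(C\e)^p$.
\end{proof}

\begin{lemma}\label{lem:infl}
If $F$ has depth $T$, then with $\Lambda=e^{C_0(1+T)}$ and $C_0$ absolute,
\[\|\ind_Y(F(\omega+Y)-F(\omega))\|_{L^4(\PP)}\le\Lambda\,(|Y|+H(Y)).\]
\end{lemma}

\begin{proof}
Run $\omega+Y$ and $\omega$ with the same noise. Initially only $Y$ is \emph{explored}. When an unexplored particle comes within $\e$ of an explored one in either system, declare its cluster explored. The unexplored particles are the same in both systems, and evolve by themselves between these times.

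Let $q(s)$ be the sum of $|\mathcal C|+H(\mathcal C)$ over $Y$ and the clusters explored before time $s$. By energy conservation, the sum of $1+|v|$ over explored particles is at most $Cq(s)$. It is thus enough to bound $q(T)$.

The explored trajectories are determined by the previous contacts and by the noise of explored particles. We may therefore iterate Lemma \ref{lem:flux}, dropping each time the condition that the contact is the first one. Take $k\ge q(0)$ and a small constant $\theta_0$. Suppose $j\ge1$ is the first index with $q(j\theta_0)>2^jk$. Up to the contact which crosses this threshold, we have $q\le2^ik$ in the $i$-th interval, and the added clusters contribute at least $2^{j-1}k$ to $q$. The exponential moment bounds the probability of this by
\[\exp\Big(-2^{j-2}k+C\theta_0\sum_{i\le j}2^ik\Big)\le\exp(-2^{j-3}k).\]
Hence $\PP(q(T)>2^{1+T/\theta_0}k)\le Ce^{-k/4}$.
\end{proof}

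\subsection{One time step}
Given $F$, put
\[G_k(Z)=\E[\ind_ZD_ZP^kF].\]
We assume that all the functionals $P^kF$ under consideration have depth $T\le\ell$.

Let $\mathcal I(z)$ be the set of particles $l$ whose free trajectory enters the $\e$-ball around that of $z$ during $[0,\delta]$. For $|v|\le\ell$, its measure is $\delta\mathfrak n(v)$ up to a negligible error, where $\mathfrak n(v)=\pi\int|u|M(v_*)\,dv_*\ge1$. We call $l$ \emph{clean} if the contact time lies in $[\eta,\delta-\eta]$ and
\[|v|,|v_*|\le\ell,\qquad|u\cdot\nu|\ge\eta,\qquad|u\times\nu|\ge\eta .\]
This removes a set of measure $\tilde O(\eta)$. We write $z^+,l^+$ for the states at time $\delta$ under free motion, and $z',l'$ for those under the two-body dynamics.

\begin{lemma}\label{lem:step}
Let $Z$ have $n\le\ell$ particles, with speeds at most $\ell$, whose free trajectories do not meet during $[0,\delta]$. Let $\mathcal I_i\subset\mathcal I(z_i)$ satisfy $m(\mathcal I(z_i)\setminus\mathcal I_i)\le\delta^2$. Assume that each $l\in\mathcal I_i$ is clean, and that the free and scattered trajectories of $(z_i,l)$ avoid the other particles of $Z$. Then, with $Z_i=Z^+-z_i^+$,
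\begin{align}
G_{k+1}(Z)={}&\Big(1-\delta\sum_i\mathfrak n(v_i)\Big)G_k(Z^+)\notag\\
&+\sum_i\int_{\mathcal I_i}\big[G_k(Z_i,z_i',l')-G_k(Z_i,z_i^+,l^+)\big]dm(l)\label{branch}\\
&+\sum_i\int_{\mathcal I_i}\big[G_k(Z_i,z_i')+G_k(Z_i,l')-G_k(Z_i,l^+)\big]dm(l)+\tilde O(2^n\Lambda\delta^{3/2}).\label{gain}
\end{align}
On the right, every argument is averaged over a noise step.
\end{lemma}

\begin{proof}
Call $\omega$ good in two cases. In the first, it has no point in $\bigcup\mathcal I(z_i)$, and its flow avoids the free trajectories of $Z$. In the second, it has exactly one such point $l$, which lies in some $\mathcal I_i$, and the flow of $\omega-l$ avoids the free and scattered trajectories of $Z+l$.

The other configurations have probability $\tilde O(\delta^2)$. If there is a point $l$, this follows from \eqref{gnz} and Lemma \ref{lem:flux}. Otherwise, either there is an initial overlap, or a particle which meets $Z$ has met another one earlier in the step. For the latter event, use Lemma \ref{lem:flux} at the contact, and again backwards along the line of the incoming particle.

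Write $F'=\E_{\mathcal R}(P^kF)\circ\mathcal R$. For good $\omega$,
\[D_ZP^{k+1}F(\omega)=D_{Z^+}F'(\phi_\delta\omega)+\sum_i\sum_{l\in\omega\cap\mathcal I_i}D_{Z_i}\big[F'(\tilde\omega+z_i'+l')-F'(\tilde\omega+z_i^++l^+)\big],\]
where $\tilde\omega=\phi_\delta(\omega-l)$. Expand with $F'(\cdot+a+b)-F'=D_aD_bF'+D_aF'+D_bF'$. Give each term its indicator, which equals $1$ for good $\omega$. Then take expectations, using \eqref{gnz} and stationarity.

By Lemma \ref{lem:infl} and H\"older's inequality, bad configurations contribute $\tilde O(2^n\Lambda\delta^{3/2})$ to the terms without $l$. Given $l$, the configuration is bad, or the exponential in \eqref{gnz} differs from $1$, with probability $\tilde O(\delta)$. This contributes $\tilde O(2^n\Lambda\delta^{7/4})$.
\end{proof}

\subsection{The main part}
Define
\begin{equation}\label{J}
J(f)=\sum_{z\in\omega}f(z)\ind_z(\omega-z)-\int f(z)\ind_z(\omega)\,dm(z).
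\end{equation}
By \eqref{gnz}, $\E[FJ(f)]=\int f\,\E[\ind_zD_zF]\,dm$. Taking $F=S_f$ and $F=J(f)$ shows that $\E[S_fJ(f)]$ and $\E J(f)^2$ both equal $(1+O(\e))\int f^2dm$. With \eqref{static}, this gives $\Var(S_f-J(f))\le C\e\int f^2dm$. Hence, for $|f|\le C(1+|v|)$,
\[\Cov(S_f,P^kF)=\int fG_k\,dm+O(\e^{1/2}\mu).\]
Integrate Lemma \ref{lem:step}, with $n=1$, against $g\,dm$. Speeds above $\ell$ are negligible. In the one-particle terms, change variables to the states at the end of the step, and use Taylor's formula for $g$. They add up to $\int(g+\delta Ag)G_k\,dm+\tilde O(\mu\Lambda\delta^2)$. Therefore
\begin{equation}\label{main}
\Cov(S_g,P^{k+1}F)-\Cov(S_{g+\delta Ag},P^kF)=B_k(F)+\tilde O(\mu\Lambda\delta^{3/2}),
\end{equation}
where, with the same noise average,
\[B_k(F)=\int g(z)\int_{\rm clean}\big[G_k(z',l')-G_k(z^+,l^+)\big]dm(l)\,dm(z).\]

Note that $B_0(S_h)=0$. Apply \eqref{main} with $\sigma=0$, $g=h$, and any step length in $[\delta,2\delta]$. It gives $\E(\zeta^s(h)-\zeta^0(h))^2\lesssim\delta$ for $s\in[\delta,2\delta]$, and then for $s\le\delta$ by the triangle inequality. So it suffices to prove Theorem \ref{thm:quant} for $t\in\delta\mathbb N$, with the integral replaced by a Riemann sum.

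\section{Estimation of the recollisions for regular potentials}\label{sec:reg}

\begin{prop}\label{prop:reg}
In case {\rm(R)}, for $k\delta\le T\le\sqrt\ell$, we have $B_k(S_h)\lesssim\mu\delta\,\e^{1/30}e^{C\sqrt\ell\,T}$.
\end{prop}

Summing \eqref{main} over $k$ then proves Theorem \ref{thm:quant} in case (R).

Regard configurations as measures on labels times phase space. Two inserted particles $a,b$ \emph{interfere} in $\omega$ before time $t$ if $D_aD_b\phi_s(\omega)\ne0$ for some $s\le t$.

\begin{lemma}\label{lem:super}
If no two of $a_1,a_2,a_3$ interfere before time $t$, then for $s\le t$,
\[\phi_s(\omega+a_1+a_2+a_3)=\phi_s(\omega)+\sum_iD_{a_i}\phi_s(\omega).\]
\end{lemma}

\begin{proof}
At each time, each particle of $\omega$ is displaced by at most one insertion. So $\phi_s(\omega)+\sum_i\varsigma_iD_{a_i}\phi_s(\omega)$ is a configuration for every $\varsigma\in\{0,1\}^3$. Its accelerations are affine in $\varsigma$, and each pair force depends on at most two coordinates of $\varsigma$. The defect in Newton's equations is thus a polynomial of degree at most two in $\varsigma$. It vanishes at seven vertices of the cube, hence at the eighth.
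\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
Let $p(t;a,b)$ be the probability that $\ind_{\{a,b\}}=1$ and that $a,b$ interfere before time $t$. By Lemma \ref{lem:infl}, $G_k(a,b)\lesssim\Lambda p(T;a,b)^{3/4}$.

\emph{A recursion for $p$.} Let $a,b$ move freely until their first contact with the gas. Suppose that a single particle $l$ hits $a$, and wait a further time $\e^{1/2}$. Suppose that the collision is then over and that nothing else has touched these trajectories. The systems with and without $a$ are now $\tilde\omega+a'+l'$ and $\tilde\omega+l$. By Lemma \ref{lem:super}, $a$ and $b$ can interfere only if one of the pairs
\[(a',b),\quad(l',b),\quad(l,b),\quad(a',l')\]
interferes in $\tilde\omega$. By Lemma \ref{lem:flux}, the law of the contact and of $\tilde\omega$ is bounded by the flux measure times $\PP$. We iterate this bound, and obtain sequences of pairs weighted by products of flux measures. The choice $(a',l')$ is called a \emph{birth}. The initial contact in $B_k$ is also a birth.

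We stop and bound $p$ by $1$ in the following cases.
\begin{enumerate}
\item The total kinetic energy $E$ of the particles introduced exceeds $\ell$, or there are more than $\ell^2$ contacts.
\item A contact involves a larger cluster, has $|u\times\nu|\le\e^{1/4}$, is disturbed by the gas during the waiting time, or occurs within time $\e^{1/20}$ of a birth.
\item The pair is at distance at most $\e^{1/3}$, at a time $s\ge\e^{1/20}$ after the last birth.
\end{enumerate}
These cover all failures of the above suppositions. Before (1) occurs, speeds are $O(\sqrt\ell)$. Sequences with $r$ contacts thus have weight at most $(C\sqrt\ell\,T)^r/r!$, even with a factor $e^{E/2}$. Relative to the initial mass $C\mu\delta$, cases (1) and (2) have weight $\tilde O(\e^{1/20})e^{C\sqrt\ell\,T}$.

\emph{Case {\rm(3)}.} Let $v_1,v_2$ be the velocities at the last birth. Scattering preserves the flux measure, so $v_1-v_2$ has density $\tilde O(1)$ given the earlier contacts. Parametrize the later contacts by their times and by $(u,\nu)$. The relative position is then
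\[s(v_1-v_2)+\Gamma(s)+\tilde O(\e^{1/2}),\]
where $\Gamma$ is $\tilde O(1)$-Lipschitz and does not depend on $v_1,v_2$. Restrict $(v_1,v_2)$ to one of $\tilde O(1)$ unit cubes, and bound each later Maxwellian by the value of $CM^{1/2}$ obtained from the center of the cube. The later weights no longer depend on $v_1,v_2$, and still sum to at most $e^{C\sqrt\ell\,T}$.

Case (3) puts $v_1-v_2$ within $\e^{1/4}$ of a curve $(y-\Gamma(s))/s$, where $y$ is one of $\tilde O(1)$ periods of the torus. These curves have length $\tilde O(\e^{-1/10})$, so this set has volume $\tilde O(\e^{2/5})$. Jensen's inequality concludes the proof.
\end{proof}

\section{A quasi-orthogonality estimate}\label{sec:orth}

For a measure $\pi=f\,dm^{\otimes n}/n!$ with $f$ symmetric, put $\|\pi\|^2=\int f^2dm^{\otimes n}/n!$. It is important that the next bound loses no factor $C^n$.

\begin{prop}\label{prop:bessel}
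Let $1\le n\le\ell$, and let $\pi$ be supported where all mutual distances exceed $\e^{1/2}$. Then
\[\Big|\int\E[\ind_ZD_ZF]\,d\pi(Z)\Big|\le4(\Var F)^{1/2}\|\pi\| .\]
\end{prop}

\begin{proof}
Tile the torus by cubes of side about $\e^{3/4}$. Remove the $\e$-neighborhood of the faces, and call the remaining pieces cells. Given the configuration outside the cells, the cells are independent. If $\varphi$ is supported in a cell, then $J(\varphi)$ depends on no other cell, and has conditional mean zero by \eqref{gnz}. The conditional correlation measures are bounded by $m$ and $m\otimes m$. So the conditional $L^2$ norm of $J(\varphi)$ is at most
\[\|\varphi\|_{L^2(m)}+2\|\varphi\|_{L^1(m)}\le(1+C\e^{1/8})\|\varphi\|_{L^2(m)}.\]
On a product of $n$ distinct cells, the tensor product of the operators $J$ thus has norm at most $2$. Different sets of cells give orthogonal centered variables. Moreover,
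\[\E[FJ(\varphi_1)\cdots J(\varphi_n)]=\int\prod_i\varphi_i(z_i)\,\E[\ind_ZD_ZF]\,dm^{\otimes n}.\]
This proves the bound, with constant $2$, when all points lie in cells. For a uniform translate of the tiling, this happens with probability $q(Z)\ge1/2$. Apply the bound to the restriction of $f/q$ and average over the translate.
\end{proof}

\section{Estimation of the recollisions in presence of noise}\label{sec:noise}

From now on we are in case (S).

\begin{prop}\label{prop:noise}
Let $k_0=j_0\theta/\delta$ and $k_0<k_1\le k_0+\theta/\delta$, with $j_0\in\mathbb N$. Assume either that $j_0=n_*$ and $F$ has depth $n_*/2$, or that $j_0\le n_*$ and $F=S_h$. Then, for some absolute $c>0$,
\[\Big|\sum_{k_0\le k<k_1}B_k(F)\Big|\le\e^c\mu .\]
\end{prop}

We first deduce a long time bound for $C^\sigma_{k\delta}(g,h)=\mu^{-1}\Cov(S_g,P^kS_h)$. For $j_0=n_*$, let
\[X=(P^*)^{k_1}S_g-(P^*)^{k_0}S_g-\delta\sum_{k_0\le k<k_1}(P^*)^kS_{Ag}.\]
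The adjoint $P^*$ is a noise step followed by a backward flow, so $X/C$ has depth $n_*/2$. The sum of the left sides of \eqref{main} is $\Cov(X,F)$. Taking $F=X/C$, and decreasing $c$ if needed, we get $\Var X\le C\e^c\mu$. Hence $|\Cov(X,P^jS_h)|\le C\e^{c/2}\mu$ for \emph{every} $j\ge0$. The first $n_*$ intervals of length $\theta$ are covered by the second case of the proposition. Summing over intervals gives, for all $k$,
\begin{equation}\label{noisy}
\Big|C^\sigma_{k\delta}(g,h)-C_0(g,h)-\delta\sum_{j<k}C^\sigma_{j\delta}(Ag,h)\Big|\le C(1+k\delta)\e^{c/2}.
\end{equation}

\subsection{Histories}
We iterate Lemma \ref{lem:step}, starting from $B_k$, and leave the terms \eqref{gain} unexpanded. A \emph{history} starts with the contact in $B_k$. Its particles move freely and are rotated after each step. In each step there is at most one \emph{vertex}, where a parent $z$ acquires a partner $l$. According to the term chosen in \eqref{branch}, the vertex is \emph{real}, with outcome $(z',l')$, or \emph{virtual}, with outcome $(z^+,l^+)$ and a minus sign. Given the noise, the weight of a history is
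\[\pm g(z)\,w\,dm(z)\prod dm(l),\qquad w=\prod_{\text{steps without vertex}}\Big(1-\delta\sum_i\mathfrak n(v_i)\Big).\]

Each vertex carries four velocities. For a real vertex they are $v,v_*,v',v_*'$. For a virtual one they are $v,v_*$, and the two velocities obtained by scattering $(z^+,l^+)$ backwards. Start with the space-time line of the first parent. At each vertex, add the three straight lines through it whose velocities are not that of the parent. The \emph{lines of the vertex} are these three and the line of the parent. All lines are extended over the whole time interval. Each particle follows its current line up to an error $\e^{1/2}$.

Put $\rho=\eta^{13}$. A history is \emph{generic} if:
\begin{itemize}
\item its contacts are clean;
\item the velocities of distinct lines differ by at least $\eta^6$;
\item two lines are within distance $\rho$ only within time $\eta/2$ of a common vertex.
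\end{itemize}
We let $\mathcal I_i$ be the set of $l$ for which both extensions of the history are generic, and restrict $B_k$ in the same way. By Lemma \ref{lem:lines}, Lemma \ref{lem:step} applies.

\begin{lemma}\label{lem:unique}
Given the final configuration and the rotations of its particles, there are at most four generic histories.
\end{lemma}

\begin{proof}
Run the configuration backwards. Each meeting must be a vertex, and there are four choices at each: its type, and which particle is the parent. Suppose that a second history first departs from a given one at a vertex $q$. Its parent then follows one of the three lines created at $q$, which belong to no earlier vertex. By induction, all particles of the second history follow lines of the first, and those which have departed meet nobody. Since all particles must eventually merge, $q$ is the initial vertex.
\end{proof}

For $j=1,2$, let $\mathbf Q_j$ be the law of the following process. The first contact has the normalized law $dm(z)\,dm(l)$. Afterwards each particle branches independently, with probability $j\,dm(l)$ per step, capped at total probability $1$. Each vertex is real with probability $1/2$. On histories with $n\le\ell$ particles and speeds at most $\ell$, the sum of all $(\delta\mathfrak n)^2$ is $\tilde O(\delta)$. The weight $\pi$ therefore satisfies
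\begin{equation}\label{Q}
|\pi|\le C\mu2^n\,\mathbf Q_1,\qquad w|\pi|\le C\mu\,\mathbf Q_2 .
\end{equation}

\subsection{Sampling}
A \emph{checkpoint} is a time at which the index of $G_k$ is a multiple of $\theta/\delta$. We \emph{stop} a history one checkpoint after the first one at which it has at least $n_*$ particles, or when $k=0$. We \emph{discard} it as soon as it has $2n_*$ particles or kinetic energy above $C_1n_*$.

All depths are at most $n_*$, so $\Lambda\le e^{2C_0n_*}$. By \eqref{Q}, the errors of Lemma \ref{lem:step} add up to $\tilde O(\mu16^{n_*}\Lambda\delta^{1/2})$.

Discarded histories contribute at most $\tilde O(\mu16^{n_*}\Lambda)$ times their $\mathbf Q_1$-probability. The energy of each new particle has a bounded conditional exponential moment. The energy threshold is thus reached first with probability at most $C^{n_*}e^{-C_1n_*/2}$. Below it, the total branching rate is at most $C_2n_*$. Reaching $2n_*$ particles requires $n_*$ branchings within two consecutive intervals, which has probability $\tilde O((2eC_2\theta)^{n_*})$. Choosing $C_1$ large and then $\theta$ small, the discarded histories contribute at most $\mu e^{-n_*}$.

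\subsection{The terms \eqref{gain}}
At a given step, these terms integrate $G_k$ against a measure of total variation at most $\mu C^n$. We bound its density at $Z$. The last vertex involves some $a\in Z$ and a particle $y$ which is integrated out. In all three terms, the velocity of the parent differs from that of $a$.

Going backwards, the parent must meet a trajectory reconstructed from a subset of $Z-a$. Given the noise, there are at most $8^n$ of these, each with $\tilde O(1)$ straight pieces. By genericity, the line of the relevant piece is at distance at least $\rho/2$ from the last vertex. So the velocity of the parent lies within $\tilde O(\e^{1/2}/\rho)$ of one of $\tilde O(8^n)$ straight lines in $\R^3$. By \eqref{iso}, the corresponding $y$ have measure $\tilde O(8^n\eta)$.

By Lemma \ref{lem:unique}, the density is $\tilde O(C^n\eta)$, and the squared norm is $\tilde O(\mu C^n\eta)$. Proposition \ref{prop:bessel} bounds the sum of all terms \eqref{gain} by $\tilde O(\mu C^{n_*}\eta^{1/2}/\delta)$.

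\subsection{Stopped histories}
Let $L=2K+2$. A \emph{chain} consists of $L$ consecutive vertices of one parent, all real.

\emph{Histories without a chain.} Under $\mathbf Q_2$, each particle present at a checkpoint produces a chain before the next one with probability at least $c_3(L,\theta)>0$, independently of the others. This uses only $\mathfrak n\ge1$. A history stopped by its size has had $n_*$ such trials in its last interval. If $j_0=n_*$, a history stopped at $k=0$ has had a trial in each of $n_*$ intervals. If $F=S_h$, the latter histories contribute nothing, because $G_0(Z)=0$ for $n\ge2$.

Let $\pi_{j,n}$ be the measure of final configurations of the contributing histories without a chain, stopped at checkpoint $j$ with $n$ particles. For fixed noise and fixed combinatorial data, the map from the contacts to the final configuration preserves $m^{\otimes n}$. Jensen's inequality over the noise, Lemma \ref{lem:unique} and \eqref{Q} give
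\[\sum_{j,n}\|\pi_{j,n}\|^2\le C\int_{\text{no chain}}w\,d|\pi|\le C\mu(1-c_3)^{n_*}.\]
By Proposition \ref{prop:bessel}, these histories contribute $\tilde O(\mu(1-c_3)^{n_*/2})$.

\emph{Histories with a chain.} Consider a chain of a particle $a$, and the rotation of $a$ which follows its last vertex. Fix the state of $a$ after this rotation, its other rotations, and the outgoing states of the $L$ partners. Draw this one rotation again and run $a$ backwards. We speak of a \emph{success} if $a$ again has a complete collision with each partner, within the same step. The chain is \emph{fragile} if a success has probability at most $\eta^{1/2}$.

By Lemma \ref{lem:fragile}, histories with a chain which is not fragile contribute $\tilde O(\mu C^{n_*}\Lambda\delta^{-L}\eta^{1/2})$.

For the remaining histories we bound the density at $Z$. The fixed data of a chain are specified by $a$, by the $L$ steps, and by $L+1$ disjoint subsets of $Z$ with the choices made in their reconstruction. There are $\tilde O(\delta^{-L}8^{(L+1)n})$ possibilities. For each of them, the data, and hence fragility, do not depend on the distinguished rotation. The existence of the history requires a success for that rotation. The density is therefore $\tilde O(C^n\delta^{-L}\eta^{1/2})$. By Proposition \ref{prop:bessel}, these histories contribute $\tilde O(\mu C^{n_*}\delta^{-L/2}\eta^{1/4})$.

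Choose $c_1$ so that $\delta^{-L}\le\eta^{-1/8}$, and then $c_2$ small. All the bounds of this section are then at most $\mu$ times a positive power of $\e$. This proves Proposition \ref{prop:noise}.

\section{Removal of the noise}\label{sec:shadow}

\begin{prop}\label{prop:shadow}
There is an absolute $K$, independent of $c_1$, such that for $t\in\delta\mathbb N$ with $\mu(1+t)\le\e^{-2-1/100}$, and for $f=g$ or $f=Ag$,
\[|C^\sigma_t(f,h)-C_t(f,h)|\le C\e^{1/40}.\]
\end{prop}

Together with \eqref{noisy} and \eqref{static}, this proves Theorem \ref{thm:quant} in case (S).

\subsection{Good trajectories}
An \emph{encounter} is a maximal time interval on which a pair is within distance $\e$. A \emph{run} is a sequence of events of one pair, during which neither particle has any other event. Let $\kappa$ be a large fixed power of $\e$. A pair is \emph{near} a shell if it is within $\kappa$ of it. An exact trajectory is \emph{good} if, on $[0,t]$:
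\begin{itemize}
\item[(G1)] There are at most $\e^{-3}$ particles and $\e^{-4}$ events, and all speeds are at most $\ell$.
\item[(G2)] At most one pair is near a shell at any time, and none at the times $k\delta$. A pair near a shell has radial relative speed at least $\kappa^{1/3}$.
\item[(G3)] During each encounter, the pair belongs to a group of at most four particles which meets no other particle.
\item[(G4)] The triangles and tetrahedra of velocities in the proof of Lemma \ref{lem:rigid} have area or volume at least $\kappa$. The distance in its last case is at least $\kappa$.
\end{itemize}
By Lemma \ref{lem:good}, good trajectories have probability $1-O(\e^{1/20})$.

Fix one, and write its state as $Z=(X,V)$. Choose at most $\kappa^{-C}$ times $0=t_0<\dots<t_q=t$, including the times $k\delta$. We ask that they be $\kappa^3$ away from each other and from the events, and that each interval contain at most one event. By (G1) and (G2), the flow map $\psi_j$ of the $j$-th interval has $C^2$ norm at most $\kappa^{-C}$ on a ball of radius $\kappa^C$. Define
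\[\mathcal M(Z_0,\dots,Z_q)=\big(X_0,\ (Z_{j+1}-\psi_j(Z_j))_{j<q},\ X_q\big).\]

\begin{prop}\label{prop:inverse}
At a good trajectory, $\|(D\mathcal M)^{-1}\|\le\kappa^{-C}$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:shadow}]
Fix the number of particles and the rotations. Including the rotations in the maps $\psi_j$ gives a map $\mathcal M^\sigma$ which is $\sigma\kappa^{-C}$-close to $\mathcal M$ in $C^1$. For $K$ large, the inverse function theorem gives a locally unique noisy trajectory within $\sigma\kappa^{-C}\le\e^{10}$ of the good one, with the same $X(0)$ and $X(t)$. Let $\Psi$ be the resulting map on initial data.

Two good trajectories with the same image are $\sigma\kappa^{-C}$-close at the times $t_j$ of the first, and have the same end positions. They coincide, since $\mathcal M$ is injective on a ball of radius $\kappa^C$. So $\Psi$ is injective.

Block elimination gives $|\det D\mathcal M|=|\det\partial X(t)/\partial V(0)|$. Since $\Psi$ preserves $(X(0),X(t))$, its Jacobian is $|\det D\mathcal M/\det D\mathcal M^\sigma|=1+O(\e)$. The Gibbs density also changes by a factor $1+O(\e)$. We can thus couple the two stationary dynamics so that, with probability $1-O(\e^{1/20})$, they are $\e^{10}$-close at times $0$ and $t$.

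The functions $f,h$ are $\tilde O(1)$-Lipschitz on $|v|\le\ell$. For $\LL_\Phi g$ this is seen by taking $(u,\nu)$ as variables of integration. On the exceptional event, use the $L^4$ bound in \eqref{static}.
\end{proof}

\subsection{The linearized flow}
Let $(w,p)=(\delta X,\delta V)$ solve the linearized dynamics, with jumps of size at most $1$ at the times $t_j$, and with $|w(0)|,|w(t)|\le1$. Put $S=1+\sup(|w|+|p|)$. Proposition \ref{prop:inverse} amounts to $S\le\kappa^{-C}$.

In free flight, $\dot w=p$ and $\dot p=0$. At an event of the pair $(i,j)$ we have $V^+-V^-=\gamma n$, with $n=\nabla_X|x_i-x_j|$. Since $\Phi$ is nonincreasing, $\gamma>0$ for inward crossings, outward crossings and reflections alike. By (S) and (G2), $\gamma\ge\kappa$. If $\tau$ is the variation of the time of the event, then
\[y:=w^-+\tau V^-=w^++\tau V^+,\qquad y\cdot n=0,\qquad|\tau|\le\kappa^{-C}S.\]
Also $p^+-p^-=(\delta\gamma)n+\gamma\,Dn(y)$, and energy conservation gives $V^+\cdot p^+=V^-\cdot p^-$. It follows that
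\begin{align}
w^+\cdot p^+-w^-\cdot p^-&=\gamma\,|y_i-y_j|^2/|x_i-x_j|,\label{mono}\\
|w^+|^2-|w^-|^2&=-2\tau^2(U^+-U^-).\label{norm}
\end{align}
Summing the variations of $w\cdot p$ and using \eqref{mono}, we get
\[\int_0^t|p|^2+\sum_{\rm events}\gamma\frac{|y_i-y_j|^2}{|x_i-x_j|}\le\kappa^{-C}S.\]
Write $\approx$ for equality up to $\kappa^{-C}\sqrt S$. Then $p\approx0$, and $y_i\approx y_j$ at each event. Call $\xi=(y_i,\tau)\in\R^4$ the \emph{displacement} of the event. If a particle flies with velocity $v$ between two of its events, its component of $w$ is almost constant, so
\begin{equation}\label{flight}
\xi-\xi'\approx(\tau-\tau')(v,1).
\end{equation}

For hard spheres the right side of \eqref{norm} vanishes. Here it does not, and we need the following lemma.

\begin{lemma}\label{lem:rigid}
All events of a pair during one encounter have the same displacement, up to $\approx$. If the encounter is in progress at time $0$, this displacement is $\approx0$.
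\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:inverse}]
Sum \eqref{norm} over the events of one encounter up to a time $s$. By the lemma, $\tau^2$ can be factored out, with an error $\kappa^{-C}S^{3/2}$. If the encounter began after time $0$, the rest telescopes to $-2\tau^2\Phi(|x_i(s)-x_j(s)|/\e)\le0$. Otherwise $\tau\approx0$. Free flights and jumps contribute at most $\kappa^{-C}S^{3/2}$ to $|w(s)|^2$. Hence $S^2\le\kappa^{-C}S^{3/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
By (G3), it suffices to show $\xi_a\approx\xi_b$ for consecutive events $a,b$ of the pair $(1,2)$ in an isolated group of at most four particles. Time $0$ can play the role of $a$, with $\xi_a=0$. Subtracting $\xi_a$ everywhere, we assume $\xi_a=0$.

We argue by induction on the number, at most five, of other pairs which have an event between $a$ and $b$. By the induction hypothesis, each of these pairs has a single displacement on this interval. So only a bounded number of the deductions below multiply the errors by $\kappa^{-C}$.

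By \eqref{flight}, a cycle of flights with affinely independent velocities forces all the displacements along it to agree. In particular, a run has a single displacement. Call a set of particles \emph{rigid} if their last events have the same displacement. An event inside a rigid set has this displacement too, because the relative speed is at least $\kappa$.

$(*)$ Suppose that three particles are rigid, and that the fourth starts a run with one of them, whose velocity was $u$. Consider the next event between a particle $j$ of this run and one of the two others, $i$. It closes a cycle with the triangle of velocities $(u,v_j,v_i)$. From then on all four particles are rigid.

Initially $\{1,2\}$ is rigid, with velocities $u_1,u_2$. Unless their next event is $b$, one of them starts a run $R$, say $2$ with $3$. If the next event outside $R$ is between $1$ and $j\in\{2,3\}$, the triangle $(u_2,v_j,u_1)$ makes $\{1,2,3\}$ rigid, and $(*)$ concludes. Otherwise $4$ starts a run $R'$ with some particle $k$, whose velocity was $u$.

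If $k=1$, the next event outside $R$ and $R'$ is between a particle $j$ of $R$ and a particle $i$ of $R'$. The tetrahedron $(u_2,v_j,v_i,u_1)$ makes all four rigid. Otherwise write $\{2,3\}=\{k,k'\}$, and consider the next event outside $R'$.
\begin{itemize}
\item If $1$ meets $j\in\{k,4\}$, use the tetrahedron $(u_2,u,v_j,u_1)$.
\item If $1$ meets $k'$, the triangle $(u_2,v_{k'},u_1)$ shows that this event and $R$ have displacement $0$. We are then in the situation $(*)$.
\item If $k'$ meets $i\in\{k,4\}$, the triangle $(u,v_i,v_{k'})$ makes $\{2,3,4\}$ rigid, until $1$ meets some $j$. At that event \eqref{flight} gives $\tau(u_1-v_j)\approx\tau_R(u_2-v_j)$. By (G4), $u_1$ is at distance at least $\kappa$ from a line through $u_2$ and $v_j$. So this event has displacement $0$. If it is not $b$, apply $(*)$ with $1$ as the fourth particle. The closing event occurs no later than $b$.
\end{itemize}
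In all cases $\xi_b\approx0$.
\end{proof}

\appendix

\section{The limit operators for step potentials}\label{app:op}

\subsection{Rounded potentials}
Let $b\in(0,1)$ be the impact parameter, $\varphi(y)=y^2+4\Phi(b/y)/|u|^2$, and $Y(p)=\sup\{y:\varphi(y)\le p\}$. For both kinds of potentials,
\[\frac{\pi-\vartheta}2=\int_0^{Y(1)}\frac{dy}{\sqrt{1-\varphi(y)}}=Y(1)+\frac12\int_0^1\frac{Y(1)-Y(p)}{(1-p)^{3/2}}\,dp .\]
Since $\varphi(y)-y^2$ is nondecreasing, $Y^2$ is $1$-Lipschitz. As $Y(1)\ge b$, we get $Y(1)-Y(p)\le(1-p)/b$. The bounds $\Phi(r+\beta)\le\Phi^\beta(r)\le\Phi(r)+\beta$ show that rounding changes $Y$ by at most $q=2\sqrt\beta/|u|+\beta/b$. So it changes $\vartheta$ by at most $C\sqrt{q/b}$. Integrating against $b\,db$ gives
\[|\LL_{\Phi^\beta}g-\LL_\Phi g|\le C\beta^{1/4}(1+|v|)^2\|g\|_{C^1}.\]
In regime (b) this is $o(\dd)$ in $L^2(M\,dz)$.

\subsection{Penetrable spheres}
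Put $q=4\alpha/|u|^2$. Then $\vartheta=2\arcsin(b/\sqrt{1-q})-2\arcsin b$ if $b^2<1-q$, and $\vartheta=2\arccos b$ otherwise. For $q\le1/2$ this gives
\[\int_0^1\vartheta^2b\,db=\tfrac12q^2(|\log q|+O(1)),\qquad\int_0^1\vartheta^4b\,db=O(q^3).\]
For $e\in\mathbb S^2$, let $\Gamma(e)=\sum_\pm g(\frac12(v+v_*\pm|u|e))$. The azimuthal average of the collision increment of $g$ is $\frac14\vartheta^2\Delta_{\mathbb S^2}\Gamma(u/|u|)+O(\vartheta^4(|u|^2+|u|^4))$. The region $q>1/2$ contributes $O(\alpha^3)$. Since $\mathcal Kg=8\pi\int|u|^{-3}\Delta_{\mathbb S^2}\Gamma\,M(v_*)\,dv_*$, we obtain
\[\LL_\Phi g=\tfrac12\alpha^2|\log\alpha|\,\mathcal Kg+O(\alpha^2)\quad\text{in }L^2(M\,dz).\]

\section{Geometrical estimates}

Consider a run, and the impact vector of the relative line before its first event. The relative position keeps a positive component along this vector, and so does every impulse. The relative velocity thus keeps a transverse component at least as large as that of the first impulse. For a clean contact this gives $|u|\sin\vartheta\ge\eta^2/(2\ell^2)$, hence $\sin\vartheta\ge\eta^3$. The four velocities of a vertex are therefore $\eta^5$-separated.

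The measure of $(u,\nu)$ is bounded by a rotation invariant measure of mass $\tilde O(1)$. Under the latter, given one velocity $v$ of the vertex, each of the others is $v+re$, with $r\ge\eta^5$ and $e$ uniform on the sphere. Consequently,
\begin{equation}\label{iso}
\text{it lies within $d$ of a given straight line on a set of measure }\tilde O(d/\eta^5).
\end{equation}

\subsection{Generic histories}

\begin{lemma}\label{lem:lines}
Given a generic history, the new contacts which make it non-generic have measure $\tilde O(\eta)$.
\end{lemma}

\begin{proof}
There are $\tilde O(1)$ old lines, counting periodic images. Their velocities are $\eta^6$-separated, so the parent is within $\eta^7$ of another line for a set of times of measure $\tilde O(\eta)$. Exclude these times and the contacts which are not clean. A new line then comes within $\rho$ of an old line, other than that of the parent, only if its velocity is within $\tilde O(\rho/\eta^7)=\tilde O(\eta^6)$ of a given straight line. By \eqref{iso} this has measure $\tilde O(\eta)$. The same holds for a new velocity being within $\eta^6$ of an old one.

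Two lines of the new vertex separate by more than $\rho$ in time $\eta/2$. They approach again only if their relative velocity is within angle $C\rho$ of one of $\tilde O(1)$ periods. By rotation invariance this has measure $\tilde O(\rho^2)$.
\end{proof}

\subsection{Amplification along a chain}

\begin{lemma}\label{lem:fragile}
The histories with a chain which is not fragile have total weight $\tilde O(\mu C^{n_*}\delta^{-L}\eta^{1/2})$.
\end{lemma}

\begin{proof}
Under $\mu\mathbf Q_1$, the particles whose ancestral line has $r$ vertices have intensity at most $C2^rm$. This follows by induction on $r$, from the invariance of the flux measure and $\sum_j\delta\mathfrak n(1-\delta\mathfrak n)^j\le1$. Fix the $L$ steps. By \eqref{Q} and Liouville's theorem, the final state of the parent and the outgoing states of its partners have measure at most $C^{n_*}m^{\otimes(L+1)}$. By Markov's inequality, it suffices to show that a success has measure $\tilde O(\mu\eta)$ under $m^{\otimes(L+1)}$ and the noise.

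Follow the original and the perturbed parent backwards, and let $(\Delta x,\Delta v)$ be their difference. Outside a set of relative measure $O(\eta)$, initially $|\Delta v|\ge\sigma\eta^2$. Parametrize the next partner by the time $s$, the relative position $x$ and the relative velocity $u$ at its contact with the original parent. For the perturbed pair, the angular momentum is
\[\mathbf L=(x+\Delta x+s\Delta v)\times(u+\Delta v),\]
where $\Delta x$ is taken at the start of the backward step and has $\tilde O(1)$ relevant lifts. A collision requires $|\mathbf L|\lesssim\e$, and the scattered relative velocity $\tilde u'$ is then orthogonal to $\mathbf L$. So the original scattered velocity $u'$ satisfies
\[|u'\cdot\mathbf L|\lesssim\e\,|u'-\tilde u'|.\]
Now $u'\cdot\mathbf L$ is affine in $s$, with slope $\pm|u|^2\sin\vartheta\;\Delta v\cdot e$, where $e$ is the unit normal to the plane of $x$ and $u$. Outside a set of measure $\tilde O(\eta)$, we have $|\Delta v\cdot e|\ge\eta|\Delta v|$, and $s$ is at distance at least $\eta$ from the zero of this function. Then $|u'\cdot\mathbf L|\ge\eta^7|\Delta v|$.

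The new velocity difference is $\frac12(\Delta v+\tilde u'-u')$, so it is at least $\e^{-1/2}|\Delta v|$. After $L$ collisions it exceeds $\sigma\eta^2\e^{-K-1}\ge\e^{-1/2}$. This contradicts conservation of energy.
\end{proof}

\subsection{Good trajectories}

\begin{lemma}\label{lem:good}
If $\mu(1+t)\le\e^{-2-1/100}$, then {\rm(G1)--(G4)} hold with probability $1-O(\e^{1/20})$.
\end{lemma}

\begin{proof}
(G1) follows from the flux formula and Markov's inequality. For (G2), the flux of $\PP$ into the forbidden sets is at most $\e^{-C}\kappa^{2/3}$. Indeed, each piece of their boundary either has a second constraint of width $\kappa$, or is crossed with radial speed at most $\kappa^{1/3}$. The times $k\delta$ cost $\e^{-C}\kappa$.

\emph{Proof of {\rm(G3)}.} Consider $k\le40$ particles, evolving by themselves, which are connected by contacts during a window of length $\Delta\ge\e$. Integrate relative translations in the order of the connecting contacts, first forwards and then backwards from a reference time. Each connection gives a factor $\tilde O(\Delta)$, as in \cite[Section 5]{LB}. A group of more than $20$ particles is either present initially in one cluster, or first appears with at most $40$ members. So, with probability $1-O(\e)$, all groups in windows of length $4\e^{1/6}$ have at most $20$ members.

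In such a group, let $\psi(x)=(|x|^2+\e^2)^{1/2}$ and
\[W=\sum_{i,j}\nabla\psi(x_i-x_j)\cdot(v_i-v_j).\]
This is an interaction Morawetz functional, as in \cite{CKSTT}. It does not decrease at events, since $\psi$ is convex and the impulses are repulsive. In free flight $\dot W\ge0$, and $\dot W\ge c|v_1-v_2|^2/\e$ during an encounter of $(1,2)$. Also $W=\tilde O(1)$.

Take a piece of encounter of length between $\Delta$ and $2\Delta$, with $\e\le\Delta\le\e^{1/6}$. It follows that $|v_1-v_2|\lesssim(\e/\Delta)^{1/2}$ for half of the time. By stationarity, the expected number of such pieces whose group has at least $k$ members is
\[\lesssim\frac{1+t}\Delta\,\mu\e\,(\e/\Delta)^{3/2}\Delta^{k-2}\le\e^{0.49}\Delta^{k-9/2}.\]
With $k=2$ and $\Delta=\e^{1/6}$, this excludes longer encounters. With $k=5$ and dyadic $\Delta$, it excludes groups of five. For encounters shorter than $\e$, groups of five have expected number $\tilde O(\mu(1+t)\e^3)$.

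\emph{Proof of {\rm(G4)}.} For a triangle, start at the first event of the run which its first velocity enters. For a tetrahedron, and for the last condition, start at the first event of $R$. Under the flux measure, the parameters of the particles involved have density at most $\e^{-C}$. There are at most $\e^{-C}$ choices of labels, shells and later events.

Let a particle enter a run with velocity $u$, and let $v$ be a later velocity of either member. By the remark opening this appendix, $|v-u|\ge\kappa^{1/5}$ outside a set of measure $\e^{-C}\kappa^c$. Rotating the data of the partner in the rest frame of the entering particle preserves the flux measure. So the direction of $v-u$ may be integrated as a uniform variable.

In a triangle, the third velocity belongs to the other particles, which evolve by themselves. It does not depend on this rotation, and it is $\kappa^{1/5}$ away from $u$ outside a set of measure $\e^{-C}\kappa^c$. A tetrahedron is spanned by $u_1-u_2$ and by one such vector from each of $R$ and $R'$, whose directions we integrate successively. In the last condition, $u_2$ and $v_j$ are determined by the isolated evolution of $\{2,3,4\}$, and we integrate over $u_1$.

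So (G4) fails with probability at most $\e^{-C}\kappa^c$, with $C,c$ independent of $\kappa$. It remains to take for $\kappa$ a large enough power of $\e$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ay} N. Ayi, From Newton's law to the linear Boltzmann equation without cut-off, Comm. Math. Phys. 350 (2017).
\bibitem{BT} P. B\'alint, I. P. T\'oth, Hyperbolicity in multi-dimensional Hamiltonian systems with applications to soft billiards, Discrete Contin. Dyn. Syst. 15 (2006).
\bibitem{BGS1} T. Bodineau, I. Gallagher, L. Saint-Raymond, The Brownian motion as the limit of a deterministic system of hard-spheres, Invent. Math. 203 (2016).
\bibitem{BGS2} T. Bodineau, I. Gallagher, L. Saint-Raymond, From hard sphere dynamics to the Stokes--Fourier equations, Ann. PDE 3 (2017).
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, Long-time correlations for a hard-sphere gas at equilibrium, arXiv:2012.03813.
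\bibitem{BLB} T. Bodineau, P. Le Bris, Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas, arXiv:2602.16440.
\bibitem{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Springer, 1975.
\bibitem{Ca} N. Catapano, The rigorous derivation of the linear Landau equation from a particle system in a weak-coupling limit, arXiv:1701.05465.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, Comm. Pure Appl. Math. 57 (2004).
\bibitem{DHM} Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.
\bibitem{DJW} Y. Deng, N. Jiang, Y. Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.
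\bibitem{GS} P. Gressman, R. Strain, Global classical solutions of the Boltzmann equation without angular cut-off, J. Amer. Math. Soc. 24 (2011).
\bibitem{Guo} Y. Guo, The Landau equation in a periodic box, Comm. Math. Phys. 231 (2002).
\bibitem{La} O. Lanford, Time evolution of large classical systems, Lecture Notes in Physics 38 (1975).
\bibitem{LP} G. Last, M. Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2017.
\bibitem{LB} C. Le Bihan, Long time validity of the linearized Boltzmann uncut-off and the linearized Landau equations from the Newton Law, arXiv:2408.03597.
\bibitem{LW} C. Le Bihan, R. Winter, The grazing collisions limit from the linearized Boltzmann equation to the Landau equation for short-range potentials, arXiv:2208.14918.
\bibitem{OAI} OpenAI, The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals, preprint, 2026.
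\bibitem{Ra} M. Rachid, Hypoelliptic and spectral estimates for the linearized Landau operator, arXiv:2004.09300.
\bibitem{RRT} A. Rapoport, V. Rom-Kedar, D. Turaev, Stability in high dimensional steep repelling potentials, Comm. Math. Phys. 279 (2008).
\bibitem{Ru} D. Ruelle, \emph{Statistical mechanics: rigorous results}, Benjamin, 1969.
\bibitem{Si} N. Sim\'anyi, The K-property of $N$ billiard balls II, Invent. Math. 110 (1992).
\bibitem{SC} Ya. Sinai, N. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, Russian Math. Surveys 42 (1987).
\bibitem{Sp} H. Spohn, Fluctuations around the Boltzmann equation, J. Stat. Phys. 26 (1981).
\end{thebibliography}
\end{document}
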